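\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\tr{\operatorname{tr}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cyl{g_{\mathrm{cyl}}}
\def\amb{g_{\mathrm{amb}}}

\begin{document}
\title[Nonuniqueness of complete Ricci flows]{Nonuniqueness of complete Ricci flows in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a smooth complete Ricci flow need not be determined by its initial metric in dimension four, and hence in every higher dimension. We construct a complete metric on $\R^2\times S^2$ from which two nonisometric complete Ricci flows emanate. Both have bounded curvature at every positive time. The construction uses the instability of the Euclidean Schwarzschild metric to carry a signal in from spatial infinity. Since uniqueness holds on surfaces, only dimension three is left open.
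\end{abstract}
\maketitle

\section{Introduction}

Hamilton's Ricci flow \cite{H} is the equation
$$\partial_t g=-2\Ric_g$$
for a family of Riemannian metrics. It is parabolic up to diffeomorphisms, so one expects the initial metric to determine the solution. This is true on closed manifolds. By the work of Chen and Zhu \cite{CZ} (see also \cite{K2}), it is true among complete solutions with bounded curvature, and Lee \cite{L} has weakened this bound to $|\Rm|\le C/t$.

The strong uniqueness problem asks whether any curvature bound is needed. Must two smooth complete Ricci flows with the same initial metric coincide? For the linear heat equation the corresponding statement fails, by Tychonoff's example. That example grows very quickly at infinity, however, and the nonlinearity of the Ricci flow tends to suppress such behavior. B.-L.~Chen \cite{C} made this precise for several classes of initial metrics in dimensions two and three. On surfaces the problem has been solved completely.

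\begin{thm}[Topping \cite{T2}]
Two smooth complete Ricci flows on a surface which agree at the initial time agree as long as both exist.
\end{thm}

In higher dimensions, Cheng and Zhang \cite{ChZ} used pseudolocality to prove uniqueness among $\mathcal L$-complete flows starting from almost Euclidean metrics of bounded curvature. Huang and Peng \cite{HP1,HP2} then established pseudolocality for all complete flows. They deduced short-time strong uniqueness when the initial Ricci curvature and injectivity radius are bounded below, and this answers Chen's question about Euclidean space. The examples of nonuniqueness that we know from the literature give up either completeness, as in Topping's contracting cusp \cite{T1,T3}, or smoothness of the initial data, as in the flows out of cones in \cite{AK,DOS}.

We show that strong uniqueness fails for general initial metrics, already in dimension four.

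\begin{thm}\label{main}
There are a smooth complete metric $g_0$ on $M=\R^2\times S^2$ and two complete Ricci flows $g_A(t)$ and $g_B(t)$, smooth on $M\times[0,\frac14]$, such that
$$g_A(0)=g_B(0)=g_0,$$
but $g_A(t)$ and $g_B(t)$ are not isometric for any $t>0$. Moreover, the following hold.
\begin{enumerate}[(1)]
\item Both flows are $SO(3)$-invariant and satisfy $|\Rm|\le Ct^{-5/2}$.
\item The metric $g_0$ equals the standard product metric outside a set whose volume can be made arbitrarily small.
\end{enumerate}
\end{thm}

Taking products, we obtain the following result.

\begin{thm}\label{alldim}
For every $n\ge4$ there is a smooth complete metric on $\R^{n-2}\times S^2$ which is the initial metric of two nonisometric smooth complete Ricci flows.
\end{thm}

Thus some restriction on the initial metric is necessary in the strong uniqueness theorems above, and some restriction on the curvature is necessary in Lee's theorem. We do not settle dimension three, and our initial metric has unbounded curvature.

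The construction resembles a row of dominoes. The Euclidean Schwarzschild metric is an unstable Ricci-flat metric on $\R^2\times S^2$, asymptotic to $S^1\times\R^3$. We shrink it to size $\ell$ and place it at the tip of a long thin tube which grows out of the plane $\R^2$. We call the result a \emph{switch}. While the Schwarzschild core stays at rest, it holds the tube in place, and area is fed into the plane at the rate $4\pi$. Once the core is tipped in the right direction, the tube retracts almost at once. It leaves a smooth bump whose area records the time of release. The influence of this bump on a distant switch is extremely weak, but the exponential instability of that switch makes up for the loss.

We put infinitely many switches along a ray, with sizes tending to zero. In the flow $g_A$, every switch is balanced and stays at rest for a prescribed time. In the flow $g_B$, every switch is tipped early by the early release of its smaller neighbor. This cascade starts at spatial infinity at time zero.

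Several ingredients have predecessors. The unstable mode of the Schwarzschild metric was found by Gross, Perry and Yaffe \cite{GPY}. Headrick and Wiseman \cite{HW} observed numerically that one side of it leads to a growing black hole, and Takahashi \cite{Ta} constructed an ancient flow along it. Deruelle, Ozuch and Schulze \cite{DOS} used the same instability to produce non-self-similar flows out of cones. We prove the facts that we need about this mode in Section 3. The retracting tube is modeled on Topping's contracting cusp, and we prove its stability with an idea of Anderson and Chow \cite{AC}. The switch is analyzed in Section 4, and the theorems are proved in Section 5.

\section{Preliminaries}

In this section, we fix notation and collect estimates for flows of bounded curvature. Until the last limit in Section 5, all Ricci flows are complete and have bounded curvature on compact time intervals. Such flows exist and are unique \cite{Sh,CZ}.

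We write $M=\R^2\times S^2$ and denote the first coordinate by $z$. \emph{All metrics, tensors and diffeomorphisms are invariant under the action of $SO(3)$ on $S^2$.} A metric is then a warped product $g_\Sigma+b^2g_{S^2}$ over a surface $\Sigma$. We put $\phi=\log b$, and $\tr_\Sigma$ denotes the trace over the base directions. The shrinking cylinder is
$$\cyl(t)=|dz|^2+\beta(t)^2g_{S^2},\qquad \beta(t)=\sqrt{1-2t}.$$
Let $\Box=\partial_t-\Delta$, and let $D_t$ be the time derivative in Uhlenbeck's moving frames. On symmetric $2$-tensors put $Lh=\Delta h+2\Rm(h)$, with the sign for which $\Rm(g)=\Ric$. The Ricci tensor of a Ricci flow solves $D_th=Lh$.

The letter $\ell$ denotes a small parameter, and the constants $c,C>0$ do not depend on it. A quantity is \emph{negligible} if it is $O(\ell^N)$ for every $N$. A complete metric \emph{has scale $\ell$} if its injectivity radius is at least $c\ell$ and $|\nabla^j\Rm|\le C_j\ell^{-2-j}$ for all $j$. Norms are taken with respect to the background metric in use, and $\|\cdot\|$ is the $L^2$ norm.

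\subsection{Local estimates and stability}

\begin{thm}[Pseudolocality \cite{P,CTY,Lu}]\label{pseudo}
There is $\epsilon>0$ with the following property. Let $g(t)$ be a Ricci flow on $M$. Suppose that $B_{g(0)}(o,\rho)$ is $(1+\epsilon)$-bi-Lipschitz to a Euclidean domain and that $R\ge-\rho^{-2}$ on it at time $0$. Then $|\Rm|\le t^{-1}+(\epsilon\rho)^{-2}$ on $B_{g(t)}(o,\epsilon\rho)$ for $t\le(\epsilon\rho)^2$. If also $|\Rm|\le\rho^{-2}$ on the initial ball, the term $t^{-1}$ can be omitted.
\end{thm}

\begin{lem}[Locality]\label{local}
Suppose that a Ricci flow satisfies $|\nabla^j\Rm|\le C_jt_1^{-1-j/2}$ on $B_{g(0)}(o,\rho)\times[0,t_1]$, where $\rho^2\ge t_1$. Suppose that on this ball $g(0)$ is Ricci-flat, or locally isometric to a slice of $\cyl$. Then near $o$ the flow differs from the static flow, respectively from $\cyl$, by $O(t_1^{-j/2}e^{-c\rho^2/t_1})$ in $C^j$. If $t_1\ge\ell^2$, a negligible error in the initial condition adds a negligible error to the conclusion.
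\end{lem}

\begin{proof}
The function $|\Ric|$, respectively $|\nabla\Rm|$, satisfies $\Box f\le Cf/t_1$ and vanishes initially on the ball. A Gaussian barrier bounds it near $o$, and interpolation bounds the derivatives of the tensor. Now integrate in time the equations for the metric, the connection and the curvature.
\end{proof}

Let $\bar g(t)$, $t\in[t_0,t_1]\subset[0,1]$, be a family of metrics of scale $\ell$ with \emph{error} $\cE=\partial_t\bar g+2\Ric_{\bar g}$. The Ricci--DeTurck flow $\bar g+h$ with background $\bar g$ satisfies
\begin{equation}\label{deturck}
D_th=Lh+Q-\cE,\qquad Q=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h+\cE*h.
\end{equation}
The next lemma uses only $j+2$ derivatives of the curvature of $\bar g$, except in its smoothing statement.

\begin{lem}[Stability]\label{stab}
Let $j\ge6$, and put
$$e=\|h(t_0)\|_{H^j}+\sup_t\|\cE\|_{H^j},\qquad Y(t)=e+\sup_{[t_0,t]}\|h\|.$$
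\begin{enumerate}[(1)]
\item As long as $Y$ is less than a suitable power of $\ell$, the solution exists and
$$\|h\|_{H^j}\le\ell^{-C}Y,\qquad\|Q\|_{H^3}\le\ell^{-C}Y^2.$$
The Ricci flow with the same initial metric is the pull-back of $\bar g+h$ by diffeomorphisms which move points by at most $\ell^{-C}Y$. It is within $\ell^{-C}Y$ of $\bar g$ in $H^{j-3}$. If $Y$ and $\|\cE\|_{H^{i}}$ are negligible, so is $\|h(t)\|_{H^{i}}$ for $t\ge t_0+\ell^2$.
\item Let $G$ be nondecreasing with $G(t_0)=1$. Suppose that the solution operator of $D_tw=Lw$ from time $t'$ to time $t$ has norm at most $\ell^{-C}G(t)/G(t')$ from $H^3$ to $L^2$. If $eG(t_1)$ is negligible, then the solution exists on $[t_0,t_1]$ and $Y\le\ell^{-C}eG$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale so that $\ell=1$. The estimates for $h$ in (1) are the usual energy estimates for \eqref{deturck}, combined with interpolation between $H^{j+1}$ and $L^2$. The diffeomorphisms are generated by DeTurck's vector field, which is of order $\nabla h$. For (2), Duhamel's formula gives $Y(t)\le\ell^{-C}G(t)\big(e+\int_{t_0}^tY^2/G\big)$, and a continuity argument applies.
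\end{proof}

We also use the following special case of the smoothing estimate of Topping and Yin for the Ricci flow on surfaces.

\begin{thm}[\cite{TY}]\label{TY}
Let $U>0$ be a smooth solution of $U_t=\Delta\log U$ on $B_1\times[0,1]$, where $B_1\subset\R^2$ is the unit disc. If $\int_{B_1}(U(\cdot,0)-1)_+\le1$, then $U(0,1)\le C$ for a universal constant $C$.
\end{thm}

\subsection{Rotational metrics}

A metric or tensor is \emph{rotational} if it is also invariant under $O(2)$. A rotational metric has the form
$$g=ds^2+a^2d\theta^2+b^2g_{S^2},$$
where $s$ is the distance from the \emph{axis} $\{z=0\}$. We put
$$u=\log a,\quad p=b_s,\quad q=a_s,\quad P=\frac pa,\quad F=\frac{1-q}{a^2},\quad x=\int_0^sa\,ds,\quad m=b|_{s=0}.$$
The functions $P$, $F$ and $x$ are smooth across the axis. The sectional curvatures of the coordinate planes are
$$K_1=-\frac{a_{ss}}a,\qquad K_2=-\frac{b_{ss}}b,\qquad K_3=-u_s\phi_s,\qquad K_4=\frac{1-p^2}{b^2}.$$
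The Ricci eigenvalues are $R_1=K_1+2K_2$, $R_2=K_1+2K_3$ and, twice, $R_3=K_2+K_3+K_4$. Under the Ricci flow we have $a_t=-R_2a$, $b_t=-R_3b$ and $[\partial_t,\partial_s]=R_1\partial_s$. Hence
\begin{align}
p_t&=p_{ss}+u_sp_s-u_s^2p+b^{-2}(1-p^2)p,\notag\\
q_t&=q_{ss}+(2\phi_s-u_s)q_s-2\phi_s^2q,\notag\\
P_t&=P_{ss}+3u_sP_s+b^{-2}(1-p^2-2qbP)P,\label{evol}\\
F_t&=F_{ss}+(3u_s+2\phi_s)F_s+2b^{-2}qP^2,\notag
\end{align}
and
\begin{gather}
\partial_t(a\,ds)=\big((2q+2a\phi_s)_s+2a\phi_s^2\big)\,ds,\label{area}\\
\Box u=0,\qquad\Box\phi=-\frac1{b^2},\qquad\Box b=-\frac{1+p^2}b,\qquad\Box x=-2+2\int_0^sa\phi_s^2\,ds.\label{box}
\end{gather}
Our rotational flows are asymptotic at infinity to a Schwarzschild metric or to a shrinking product, so the maximum principle applies to these equations. We call the metric \emph{monotone} if $0\le p\le1$ and $0\le q\le1$. By \eqref{evol}, this condition is preserved.

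\begin{lem}\label{reg}
Let $g(t)$ be a monotone rotational Ricci flow on $M$. Suppose that initially it has scale $\ell$ and $P^2,F\le C\ell^{-2}$. Suppose also that $m\ge c\ell$ and $\int m^{-2}dt\le C$. Then $g(t)$ has scale $\ell$, with uniform constants, on the whole time interval. In particular, no singularity forms.
\end{lem}

\begin{proof}
Since $b\ge m$, the third equation of \eqref{evol} gives $P\le C/\ell$, and the fourth then gives $F\le C\ell^{-2}$. Thus $1-Ca^2/\ell^2\le a_s\le1$. Together with $0\le p,q\le1$ and $b\ge c\ell$, this shows that all balls of radius $c'\ell$ are $(1+\epsilon)$-bi-Lipschitz to Euclidean domains, at all times. The bound $R\ge-C\ell^{-2}$ is preserved. Now apply Theorem \ref{pseudo} starting from each time, followed by Shi's estimates.
\end{proof}

\section{The unstable mode of the Schwarzschild metric}

In this section, we show that the Schwarzschild metric has one unstable direction, and that on one side of it the central sphere grows without bound. The Schwarzschild metric $g_S$ is the rotational metric with
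$$m=1,\qquad p^2=1-1/b,\qquad a=2p.$$
It has $q=b^{-2}$, $P=\frac12$, $K_1=K_4=b^{-3}$ and $K_2=K_3=-\frac12b^{-3}$. We write $r$ for the $g_S$-distance from the axis.

A rotational tensor $h$ is diagonal, with eigenvalues $(h_1,h_2,h_3,h_3)$. Put
$$S=h_2-h_1,\qquad U=h_1-h_3.$$
For trace-free $h$ we have $|h|^2=U^2+US+\frac34S^2$. For any rotational metric,
\begin{align*}
(Lh)_1&=\Delta h_1+2K_1h_2+4K_2h_3+2u_s^2S-4\phi_s^2U,\\
(Lh)_2&=\Delta h_2+2K_1h_1+4K_3h_3-2u_s^2S,\\
(Lh)_3&=\Delta h_3+2K_2h_1+2K_3h_2+2K_4h_3+2\phi_s^2U.
\end{align*}
Consequently the pair $(S,U)$ belonging to $Lh$ is
\begin{equation}\label{LSU}
\cP(S,U)+2\big((R_2-R_1)h_3-R_2S,\ (R_1-R_3)h_1+R_2S\big),
\end{equation}
where
\begin{align*}
\cP_1(S,U)&=\Delta S-4(u_s^2+u_s\phi_s)S+4\phi_s^2U,\\
\cP_2(S,U)&=\Delta U+(2u_s^2+6u_s\phi_s)S+(2K_4-4K_2-6\phi_s^2)U.
\end{align*}
For a monotone metric the off-diagonal coefficients of $\cP$ are nonnegative. We denote by $h^\pm$ the trace-free rotational tensors whose pairs are the positive and negative parts $(S^\pm,U^\pm)$. The formula for $|h|^2$ shows that two trace-free tensors with nonnegative pairs have nonnegative inner product.

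\subsection{The spectrum}

\begin{prop}\label{spec}
On $(M,g_S)$ the operator $L$ has a simple eigenvalue $\lambda>0$, and $\langle Lh,h\rangle\le0$ for all $h$ orthogonal to the eigentensor $\psi$. This tensor is rotational, trace-free and divergence-free. Its sign can be chosen so that $\psi_2\ge\psi_1\ge\psi_3$, and then
$$|\psi|\le C\tr_\Sigma\psi,\qquad\tr_\Sigma\psi\ge ce^{-Cr},\qquad|\nabla^j\psi|\le C_je^{-cr}.$$
\end{prop}

\begin{proof}
The curvature tends to zero at infinity, so the essential spectrum is nonpositive. On multiples of $g_S$ the operator is the scalar Laplacian. A trace-free tensor, not necessarily rotational, has the form $h=\xi(g_\Sigma-b^2g_{S^2})+h^\circ$, where $h^\circ$ is a trace-free tensor on $\Sigma$. With the vector $V=h^\circ(\partial_s)$, one computes
$$-\langle Lh,h\rangle=\int4|\nabla\xi|^2+|\nabla^\Sigma h^\circ|^2+4\phi_s^2|2\xi\partial_s+V|^2+4b^{-3}|V|^2-16b^{-3}\xi^2.$$
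Take $\xi=b^{-2}$ and $h^\circ=0$. In the variable $y=1/b$ the integral is a positive multiple of $\int_0^1\big(32y^2(1-y)-16y^3\big)dy=-\frac43$. So there is a rotational eigentensor $\psi$ with eigenvalue $\lambda>0$.

For general $h$, minimizing pointwise over $V$ gives
$$-\langle Lh,h\rangle\ge4\int\big(|\nabla\xi|^2-4b^{-4}\xi^2\big)=c\int\Big(\xi_p^2+\frac{\xi_\theta^2}{p^2(1-p^2)^4}-16\xi^2\Big)p\,dp\,d\theta.$$
Here $(p,\theta)$ are polar coordinates on the unit disc, and compactly supported tensors satisfy the Dirichlet condition. The first two radial Dirichlet eigenvalues of the disc are $5.78\ldots$ and $30.47\ldots$, and $p^2(1-p^2)^4<1/12$. So the last form has exactly one negative direction among radial functions, and it is positive on the other Fourier modes. This proves the first assertion.

The trace and the divergence of $\psi$ are $L^2$ solutions of $\Delta f=\lambda f$, so they vanish. Since $\Delta|\psi|\ge(\lambda-Cb^{-3})|\psi|$, the tensor $\psi$ and its derivatives decay exponentially. By \eqref{LSU} and Kato's inequality, the pairs of $\psi^\pm$ satisfy $\cP(S^\pm,U^\pm)\ge\lambda(S^\pm,U^\pm)$ weakly. Hence $\langle L\psi^\pm,\psi^\pm\rangle\ge\lambda\|\psi^\pm\|^2$, and both $\psi^\pm$ are multiples of $\psi$. We may therefore assume that $\psi=\psi^+$. Then $\tr_\Sigma\psi=-2\psi_3\ge c|\psi|$. It follows that $|\Delta\psi_3|\le C|\psi_3|$, and the Harnack inequality gives the lower bound.
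\end{proof}

\subsection{The expanding solution}

\begin{prop}\label{ancient}
There is a monotone rotational Ricci flow $g_*(t)$, $t\in\R$, with the following properties.
\begin{enumerate}[(1)]
\item As $t\to-\infty$, we have $g_*=g_S-e^{\lambda t}\psi+O(e^{2\lambda t})$ in every $H^j$. For $t\le t_1$ we have $|\nabla^j(g_*-g_S)|\le C(j,t_1)e^{\lambda t-cr}$.
\item $R\ge0$ and $P_s\ge0$.
\item $m\to\infty$ as $t\to\infty$, and there is $c_0\in(0,\frac18)$ such that $mP|_{s=0}\ge\frac12+4c_0$ for all large $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Solve \eqref{deturck} with background $g_S$ and $h(t')=-e^{\lambda t'}\psi$. The tensor $w=h+e^{\lambda t}\psi$ satisfies $w_t=Lw+Q$, where $\|Q\|\le C(e^{\lambda t}+\sup_{[t',t]}\|w\|)^2$. Since $\|e^{tL}\|=e^{\lambda t}$, Duhamel's formula gives $\|w\|\le Ce^{2\lambda t}$ up to a time independent of $t'$. Parabolic regularity gives the same bound in $H^j$. Let $t'\to-\infty$. As $\psi$ is trace-free and divergence-free, DeTurck's vector field is $O(e^{2\lambda t})$ and can be integrated from $-\infty$. This yields a Ricci flow with the stated expansion, and with
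\begin{equation}\label{ricexp}
\Ric=\tfrac\lambda2e^{\lambda t}\psi+O(e^{2\lambda t}).
\end{equation}
We extend it to its maximal time interval.

We have $\Box|\Ric|\le C|\Rm||\Ric|$. For very negative $t$ and large $r$, both $e^{\lambda t-cr}$ and $e^{\lambda(t+t')/2}$ are supersolutions. Comparing with their sum from the time $t'$ on, and letting $t'\to-\infty$, we get $|\Ric|\le Ce^{\lambda t-cr}$. This decay persists on bounded time intervals, and (1) follows by interpolation and integration. In particular $P>0$ at very negative times. The other inequalities of monotonicity, and $R\ge0$, hold up to errors which tend to zero as $t\to-\infty$. By the maximum principle they hold exactly.

Now let $(S,U)$ be the pair of the Ricci tensor. Since $4R_2=R+3S+2U$, formula \eqref{LSU} gives
\begin{align*}
\Box S&=(\cP_1-\Delta)(S,U)+2(R_3-R_2)S,\\
\Box U&=(\cP_2-\Delta)(S,U)+\tfrac12RS+\tfrac32S^2+(S+2R_1)U,
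\end{align*}
where $\Delta$ is subtracted from the diagonal entry. Because $R\ge0$, Kato's inequality shows that $(S^-,U^-)$ satisfies
$$\partial_t(S^-,U^-)\le\cP(S^-,U^-)+C|\Ric|(S^-,\ S^-+U^-)$$
weakly. Let $E$ be the trace-free tensor with this pair. Taking the inner product with $E$ and using Proposition \ref{spec}, we obtain, on any interval $(-\infty,t_1]$ of existence,
$$\tfrac{d}{dt}\|E\|\le(\lambda+Ce^{\lambda t})\|E\|.$$
On the other hand, $\|E\|=O(e^{2\lambda t})$ by \eqref{ricexp} and the sign of $\psi$. Hence $E\equiv0$. Since $S=2aP_s/b$, this proves (2).

On the axis, \eqref{evol} gives
$$m_t=\frac{2mP-1}m,\qquad(mP)_t=4mP_{ss}\ge0.$$
At very negative times $m_t=-R_3m>0$, by \eqref{ricexp}. So $2mP-1$ is positive and nondecreasing. In particular $m\ge1$, and Lemma \ref{reg} shows that the flow exists for all time. Now (3) follows.
\end{proof}

\section{A switch for the Ricci flow}

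In this section, we construct the switch and study how it is released, held and triggered. We use the parameters
\begin{gather*}
\delta=\ell^{4/5},\qquad T=\delta^{1/2000},\qquad J=\ell^{-1/100},\qquad\Lambda=\lambda\ell^{-2},\\
\eta=e^{-\ell^{-1/10}},\qquad\zeta=e^{-c_1/\delta},\qquad\varepsilon=e^{-\ell^{-11/10}},
\end{gather*}
where $c_1>0$ is a small constant. The last three are negligible, and each is smaller than every fixed power of the one before it. All statements are for $\ell$ sufficiently small.

\subsection{Construction}

We define a monotone rotational metric $\gamma$ on $M$. From now on $r$ is the $\gamma$-distance from the axis, regarded as a fixed function on $M$.
\begin{enumerate}[(a)]
\item For $r\le\frac12$ we take $\gamma=\ell^2g_S$. This is the \emph{core}.
\item On $\frac12\le r\le2$, the functions $a/\ell$ and $b$ increase to $2$ and $1$, with bounded derivatives. For $r\ge2$ we take $b=1$, and for $2\le r\le J$ we take $a=2\ell$.
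\item Fix a function $\hat a$ with $0<\hat a'\le1$, with $\hat a(y)=e^y$ for $y\le-1$, and with $\hat a'=1$ for $y\ge0$. Put $\rho=C_0\sqrt\delta$. For $r\ge J$ we join the constant $2\ell$, over a length $O(\rho)$, to a translate of $\rho\hat a(r/\rho)$.
\end{enumerate}
We choose $z$ to be the conformal coordinate with $|z|=a$ near infinity. Then $\gamma=\cyl(0)$ for $|z|\ge C\sqrt\delta$. In that region $x-a^2/2$ is a constant $X_0=O(\delta)$.

Modify $\gamma$ on $r\le\frac1{10}$ to a monotone metric on $\R\times S^1\times S^2$ for which $a$ and $b$ are constant on the new end. For $C_0$ large, its Ricci flow exists on $[0,2\delta]$ and satisfies $|\nabla^j\Rm|\le C_j\delta^{-1-j/2}$. We call it the \emph{outer flow}.

An \emph{ambient flow} is a Ricci flow $\amb(t)$, $t\in[0,T]$, which has scale $\ell_-\ge1/|\log\ell|$, satisfies $b\ge c\ell_-$, and initially equals $\cyl(0)$ on the half-plane $z^1\ge-5$. Our constants do not depend on the ambient flow. Using fixed cut-off functions on $\frac14\le r\le\frac13$ and on $\frac12\le|z|\le1$, we glue the static core, the outer flow and the ambient flow. The result is a family $\bar g(t)$, $t\in[0,2\delta]$, of scale $\ell$. We say that $\bar g(0)$ is obtained from $\amb(0)$ by \emph{inserting a switch}. By Lemma \ref{local}, the error of $\bar g$ is $O(\zeta^2)$ in every $H^j$ if $c_1$ is small.

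Let $\Psi$ be the tensor $\ell^2\psi$ on the core, cut off between $r=\frac1{10}$ and $r=\frac18$. Split a tensor $w$ by a partition $\chi_1^2+\chi_2^2=1$ whose transition lies in $\frac16\le r\le\frac15$. Proposition \ref{spec} applies to $\chi_1w$, and the curvature is $O(1/\delta)$ on the support of $\chi_2$. Hence
\begin{equation}\label{gap}
\langle Lw,w\rangle\le\Big(\Lambda+\frac C\delta\Big)\|w\|^2,\qquad\text{and}\qquad\langle Lw,w\rangle\le\frac C\delta\|w\|^2\ \text{ if }w\perp\Psi.
\end{equation}
Also $|\Ric|\le C/\delta$, and $L\Psi-\Lambda\Psi$ and $D_t\Psi$ are $O(\ell^{-C}\zeta^{1/3})$. All of this remains true for any Ricci flow within $\zeta^{1/3}$ of $\bar g$ in $C^{14}$.

\begin{defn}
A Ricci flow is \emph{tipped at time $\tau\in[0,\delta]$} if its metric at that time is isometric to $\bar g(\tau)-\eta\Psi+h$ with $\|h\|_{H^6}\le\eta^{5/4}$.
\end{defn}

\subsection{Release}

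\begin{prop}\label{release}
For each $\tau\in[0,\delta]$ there is a function $v_{\ell,\tau}\ge0$, supported in the unit disc of $\R^2$, with
\begin{equation}\label{bump}
\int v_{\ell,\tau}=2\pi X_0+4\pi\tau+O(\ell),\quad\int|z|v_{\ell,\tau}\le C\delta T^{1/2},\quad\|v_{\ell,\tau}\|_{H^{20}}\le\delta^{0.99},
\end{equation}
for which the following holds. A Ricci flow tipped at time $\tau$ exists until time $T$ and satisfies $|\Rm|\le Ct^{-5/2}$ on $[\tau,T]$. At time $T$ it is isometric to
\begin{equation}\label{output}
\amb(T)+v_{\ell,\tau}|dz|^2+h,\qquad\|h\|_{H^{20}}\le\delta^2.
\end{equation}
If $\amb=\cyl$, then $|\Ric|\ge\frac12$ everywhere for $\tau+C\ell\le t\le T$.
\end{prop}

\begin{proof}
We follow the flow along three successive model solutions.

\medskip\noindent\textbf{Step 1. The core expands.}
Fix a constant $m_0\ge100/c_0$ so large that the inequality in Proposition \ref{ancient}(3) holds at the time $t_*$ when $m=m_0$. Define $t_\eta$ by $e^{\lambda t_\eta}=\eta$, and put
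$$\tau_1=\tau+\ell^2(t_*-t_\eta)=\tau+O(\ell^{19/10}).$$
On $[\tau,\tau_1]$, replace the static core of $\bar g$ by $\ell^2g_*(t_\eta+\ell^{-2}(t-\tau))$. The new family has error $O(\zeta^2)$, and at time $\tau$ it equals $\bar g(\tau)-\eta\Psi+O(\ell^{-C}\eta^2)$. As in \eqref{gap}, the $L^2$ growth rate of the linearized equation is at most
$$\Lambda+C\ell^{-2}\eta e^{\Lambda(t-\tau)}+C/\delta.$$
So Lemma \ref{stab} applies with $G=e^{\Lambda(t-\tau)}\le C/\eta$ and $e\le2\eta^{5/4}$. The flow stays negligibly close to the new family until time $\tau_1$.

\medskip\noindent\textbf{Step 2. The tube retracts.}
Let $\hat g(t)$ be the rotational Ricci flow starting at time $\tau_1$ from the expanded core glued to the outer flow, without the ambient flow. Put $t'=t-\tau_1$, $\omega=\log(\beta/b)$ and $\kappa=(\frac12+4c_0)/(m_0\ell)$. At $t'=0$ the following hold.
\begin{enumerate}[(i)]
\item The metric is monotone, satisfies the initial conditions of Lemma \ref{reg}, and has $R\ge-C/\delta$. The gluing respects monotonicity because in the gluing region $\ell^2g_S$ has $q=\ell^2/b^2$ and $p^2=1-\ell/b$.
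\item $b\ge\min\{m_0\ell+\kappa x,\frac15\}$, because $db/dx=P\ge\kappa$ in the core.
\item $a\le3\ell$ where $x\le\ell J$. Moreover $0\le\omega\le|\log\ell|$, and $\omega$ is negligible where $x\ge C_1\ell$, for some constant $C_1$. This follows from monotonicity and from Lemma \ref{local}, applied at $r=J-1$ and at $r=4$.
\end{enumerate}
We study $\hat g$ up to the time $\tau_2=\tau_1+(C_1+1)\ell$, as long as it exists.

Since $a^2\le2x$, property (iii) shows that the inequality
$$\log a\le\log(3\ell)+\frac{x+2t'}{\ell J^{1/2}}$$
holds initially. It is preserved by \eqref{box}. Thus on the set $\{x\le\ell J^{1/4}\}$ we have
\begin{equation}\label{thin}
a\le4\ell,\qquad\int_0^sa\phi_s^2\,ds\le4\ell\int_m^\infty\frac{db}{b^2}=\frac{4\ell}m,\qquad\Box x\le-2+\frac{8\ell}m.
\end{equation}

Choose a smooth nondecreasing function $f(y)\le y$ which equals $y$ for $y\le\frac1{20}$ and equals $\frac1{10}$ for $y\ge\frac15$. We claim that
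$$b\ge\underline b:=f(y)-C_2t',\qquad y=m_0\ell+\kappa(x+c_0t'),\quad C_2=51+\sup|f''|.$$
This holds initially, by (ii). Consider a first contact point. Up to that time $m\ge m_0\ell$. Wherever $f'\ne0$, \eqref{thin} applies and gives
$$\Box y\le-(2-2c_0)\kappa,\qquad|\nabla y|=\kappa a\le4/m_0.$$
If $y\le\frac1{20}$ at the contact point, then $p=|\nabla y|$ there, and
$$\Box b\ge-\frac{1+c_0}{m_0\ell}>-\frac{(2-2c_0)(\frac12+4c_0)}{m_0\ell}\ge\Box\underline b.$$
If $y\ge\frac1{20}$, then $b\ge\frac1{25}$ and $\Box b\ge-50>\Box\underline b$. The claim follows from the maximum principle. Consequently
\begin{equation}\label{mlower}
m\ge\underline m:=m_0\ell+\frac{ct'}\ell,\qquad\int_{\tau_1}^{\tau_2}\frac{dt}{\underline m^2}\le C,\qquad\int_{\tau_1}^{\tau_2}\frac{dt}{\ell\underline m}\le C|\log\ell|.
\end{equation}
By Lemma \ref{reg}, the flow $\hat g$ exists up to time $\tau_2$ and has scale $\ell$. The form $d\phi$ satisfies $(D_t-\Delta)d\phi=2b^{-2}d\phi$ and $|d\phi|\le1/\underline m$. Interior estimates at scale $\ell$ give $|\nabla^2\phi|\le C/(\ell\underline m)$, and so
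\begin{equation}\label{mixed}
|K_2|+|K_3|+|K_4|\le C/(\ell\underline m).
\end{equation}

Next, $\Box\omega=b^{-2}-\beta^{-2}\le2\omega/\underline m^2$. Put $y=x+t'-C_1\ell$. Where $y\le2\ell$, \eqref{thin} gives $\Box y\le-\frac12$ and $|\nabla y|\le4\ell$, so $|\log\ell|\,e^{-y/\ell^{3/2}}$ is a supersolution of the heat equation there. Cutting it off between $y=\ell$ and $y=2\ell$ causes a negligible error. By (iii), \eqref{mlower} and the maximum principle, $\omega$ is negligible where $y\ge\ell$. In particular it is negligible everywhere at time $\tau_2$. By interpolation, the same holds for its derivatives.

Finally, consider $X=x-a^2/2$ on the fixed circle $|z|=\delta^{1/4}$. By Theorem \ref{pseudo} and Lemma \ref{local}, the models are negligibly close to $\cyl$ for $|z|\ge\frac12\delta^{1/4}$ until time $\tau_2$. For the outer flow, integrate \eqref{area} from $r=\frac14$ to this circle. At the inner end $q+a\phi_s=O(\ell)$. At the outer end $q+a\phi_s=1$ up to a negligible error, and $\int a\phi_s^2\,ds=O(\ell)$. The region $r\le\frac14$ of the base has area $O(\ell)$. Hence $X(\tau_1)=X_0+2\tau+O(\ell)$. On $[\tau_1,\tau_2]$ we have $X_t=O(1)$, by \eqref{area}, \eqref{thin} and the estimate for $\omega$. Therefore
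$$X(\tau_2)=X_0+2\tau+O(\ell).$$

\medskip\noindent\textbf{Step 3. The bump spreads.}
At time $\tau_2$ we replace $b$ by $\beta$, and we replace $q$ by $1$ beyond a transition region near $|z|=\delta^{1/4}$. On $\{|z|\le2\}$ this is a negligible change, and it preserves monotonicity. After a diffeomorphism supported in the unit disc, and a further negligible change, the metric becomes
$$(1+v)|dz|^2+\beta^2g_{S^2}.$$
Here $v$ is supported in $|z|\le3\delta^{1/4}$ and $\int v=2\pi X(\tau_2)$ up to a negligible error. The inequality $q\le1$ says that $v$ is radially nonincreasing, so $v\ge0$.

Let $\hat g(t)$, $t\in[\tau_2,T]$, be the Ricci flow of this metric. It remains a product, has scale $\ell$ by Lemma \ref{reg}, and satisfies $v_t=\Delta\log(1+v)$. The integral of $v$ is constant, and
$$\frac d{dt}\int|z|^2v=4\int\log(1+v)\le C\delta.$$
By Theorem \ref{TY} and scaling, $0\le v\le C$ for $t\ge C\delta$. From then on the equation is uniformly parabolic and in divergence form. The estimates of Nash and Schauder give $|\Rm|\le C/t$ for $t\ge C'\delta$, and $\|\nabla^jv(T)\|\le C_j\delta T^{-(j+1)/2}$. By Theorem \ref{pseudo} and Lemma \ref{local}, $v$ is negligible for $|z|\ge\frac14$. We let $v_{\ell,\tau}$ be $v(T)$, cut off in $\frac12\le|z|\le1$. Then \eqref{bump} holds.

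\medskip\noindent\textbf{Step 4. Stability.}
On each of $[\tau_1,\tau_2]$ and $[\tau_2,T]$, glue $\hat g$ to the ambient flow in $\frac12\le|z|\le1$. The resulting backgrounds have negligible error. We show that their linearized equations lose only a power of $\ell$. Put
$$\nu=C\big((t+\delta)^{-1}+|\log\ell|^2\big),\qquad\mu=\nu+(\ell\underline m)^{-1},$$
where the last term is omitted on $[\tau_2,T]$. Then $\int\mu\,dt\le C|\log\ell|$. By (i) and the maximum principle, $R\ge-\nu/2$ when $C$ is large. By \eqref{mixed}, all curvature components other than the Gauss curvature $K$ of the base are $O(\mu)$. Hence the positive function $f=R+\nu$ equals $2K+O(\mu)$, and any solution of $D_tw=Lw$ satisfies
$$\Box|w|\le(f+C\mu)|w|.$$
On the other hand, the equation $\Box R=2|\Ric|^2$ holds up to a negligible error, and so
$$\Box f\ge(f-C\mu)f.$$
Thus $\sup|w|/f$ grows by a factor of at most $e^{C\int\mu}\le\ell^{-C}$. Since $1\le f\le C\ell^{-2}$, the same is true of $\sup|w|$. The region $|z|\le1$ has bounded volume, and $|\Rm|\le C|\log\ell|^2$ outside it. Therefore
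$$\tfrac d{dt}\|w\|^2\le C|\log\ell|^2\|w\|^2+\ell^{-C}\sup|w|^2.$$
So Lemma \ref{stab}(2) applies with $G=1$ on both intervals. The flow stays negligibly close to these backgrounds, and all assertions follow. For the curvature bound, note that $\ell^{-2}=\delta^{-5/2}$.
\end{proof}

\subsection{Holding}

We now control the core before it is tipped. For a perturbation $h$ put
$$\alpha(t)=\frac{\langle h,\Psi\rangle}{\|\Psi\|^2},\qquad\alpha^*(t)=\sup_{[t_0,t]}|\alpha|.$$

\begin{lem}\label{cone}
Let the background be $\bar g$, or a Ricci flow within $\zeta^{1/3}$ of $\bar g$ in $C^{14}$. Let $h$ solve \eqref{deturck} with $h(t_0)=\sigma\Psi+h_0$, and suppose that $e:=\|h_0\|_{H^{10}}+\sup\|\cE\|_{H^{10}}\le2\zeta$. As long as $t\le\delta$ and $\alpha^*\le2\eta$, the solution exists, $\|h\|_{H^{10}}\le\ell^{-C}(\alpha^*+e)$, and
\begin{equation}\label{alpha}
\|h-\alpha\Psi\|+|\alpha_t-\Lambda\alpha|\le\ell^{-C}\big(e+\zeta^{1/3}\alpha^*+(\alpha^*)^2\big).
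\end{equation}
Consequently there is $C_*$ such that, once $\alpha^*\ge\ell^{-C_*}e$, the function $\alpha$ keeps its sign and $\alpha_t/\alpha\ge\Lambda/2$. If $\alpha=-\eta$ at some time, then $\|h+\eta\Psi\|_{H^6}\le\frac12\eta^{5/4}$ at that time.
\end{lem}

\begin{proof}
Put $Y=e+\sup_{[t_0,t]}\|h\|$. By Lemma \ref{stab}(1), $\|h\|_{H^{10}}\le\ell^{-C}Y$ and $\|Q\|\le\ell^{-C}Y^2$. Pairing \eqref{deturck} with $\Psi$ gives
$$|\alpha_t-\Lambda\alpha|\le\ell^{-C}(e+\zeta^{1/3}Y+Y^2).$$
The tensor $w=h-\alpha\Psi$ is orthogonal to $\Psi$, and $D_tw-Lw$ obeys the same bound in $L^2$. By the second inequality in \eqref{gap}, and since $t\le\delta$, so does $w$. A continuity argument now gives $Y\le\ell^{-C}(\alpha^*+e)$, and \eqref{alpha} follows.

When $\alpha^*\ge\ell^{-C_*}e$, the right side of \eqref{alpha} is at most $\alpha^*$. At the first such time $|\alpha|=\alpha^*$, and this equality persists because $|\alpha|$ then increases. The last assertion follows by interpolating $H^6$ between $L^2$ and $H^{10}$, which gives the bound $\ell^{-C}\eta^{7/5}$.
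\end{proof}

Consider data at a time $t_0\le\zeta$ of the form
\begin{equation}\label{input}
\bar g(t_0)+\sigma\Psi+h_0,\qquad|\sigma|\le\eta,\quad\|h_0\|_{H^{20}}\le\zeta.
\end{equation}
Run \eqref{deturck} with background $\bar g$ until $|\alpha|=2\eta$ or $t=\delta$, whichever comes first. The final value of $\alpha/\eta$ is called the \emph{outcome} of the data. We say that the switch is \emph{held} if the outcome is $-1$.

\begin{prop}\label{hold}
The outcome depends continuously on the data and the background, and it equals $\pm2$ if $\sigma=\pm\eta$. If the switch is held, the Ricci flow from \eqref{input} is tipped at time $\delta$. On $[t_0,\frac9{10}\delta]$ it is within $\zeta^{1/3}$ of $\bar g$ in $H^{17}$ and in $C^{14}$.
\end{prop}

\begin{proof}
By Lemma \ref{cone}, $\alpha$ crosses $\pm2\eta$ transversally, so the stopping time is continuous. The lemma also gives the outcome for $\sigma=\pm\eta$, and shows that a held switch is tipped at time $\delta$. If $\alpha^*$ reached $\zeta^{1/2}$ before time $\frac9{10}\delta$, it would reach $2\eta$ within a further time $C\ell^2/\delta\ll\delta$. So for a held switch $\alpha^*\le\zeta^{1/2}$ until that time, and Lemma \ref{stab}(1) applies with $j=20$.
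\end{proof}

\subsection{Triggering}

We show next that the early release of a much smaller switch at $z'=(10,0)$ tips a held switch. Define $\ell'$ by $(\ell')^{4/5}=\varepsilon$, and let $t_0=\varepsilon^{1/2000}$. Thus $\varepsilon$ and $t_0$ are the parameters $\delta$ and $T$ of the smaller switch.

\begin{prop}\label{trigger}
Let $g_A$ and $g_B$ be Ricci flows starting at time $t_0$. Suppose that $g_A(t_0)$ has the form \eqref{input} and that the switch is held. Suppose that, for some $\tau'\le\varepsilon/2$,
$$g_B(t_0)=g_A(t_0)+(v_{\ell',\tau'}-v_{\ell',\varepsilon})(z-z')\,|dz|^2+h',\qquad\|h'\|_{H^{10}}\le\varepsilon^{3/2}.$$
Then $g_B$ is tipped at some time $\tau\le\delta/2$. Until then it has curvature at most $C\ell^{-2}$.
\end{prop}

\begin{proof}
We use $g_A$ as the background, as Proposition \ref{hold} allows. Let $h$ be the solution of \eqref{deturck} corresponding to $g_B$. Here $\cE=0$, and $\|h(t_0)\|_{H^{10}}\le\varepsilon^{0.98}$ by \eqref{bump}. Define $t_1$ by $e^{\Lambda t_1}=\varepsilon^{-1/10}$, so that $t_1=\ell^{9/10}/(10\lambda)$. By \eqref{gap} and Lemma \ref{stab},
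\begin{equation}\label{crude}
\|h(t)\|_{H^{10}}\le\varepsilon^{0.97}e^{\Lambda t}\qquad\text{on }[t_0,t_1].
\end{equation}
To determine the sign of $\alpha(t_1)$, we solve the adjoint equation
$$-D_t\Theta=L\Theta-R\Theta,\qquad\Theta(t_1)=\Psi.$$
By \eqref{gap} and parabolic regularity,
\begin{equation}\label{adj}
\big\|\Theta-e^{\Lambda(t_1-t)}\Psi\big\|_{H^4}+\big\|\Theta-e^{\Lambda(t_1-t)}\Psi\big\|_{C^1}\le\zeta^{1/4}e^{\Lambda(t_1-t)}.
\end{equation}

\medskip\noindent\textbf{Claim.} At $z=z'$ and $t=t_0$ we have $|\Theta|\le C\tr_\Sigma\Theta$ and $\tr_\Sigma\Theta\ge\varepsilon^{-1/10+o(1)}$.

\begin{proof}[Proof of the Claim]
Let $\Omega=\{r\ge\sqrt\delta\}$ and $y=\tr_\Sigma\Theta$. By Proposition \ref{spec}, on $\partial\Omega$ we have
$$\tr_\Sigma\Psi\ge e^{-C\ell^{-3/5}}\gg\zeta^{1/4}.$$
Hence \eqref{adj} gives $|\Theta|\le Cy$ on $\partial\Omega\times[t_0,t_1]$. The same inequality holds on $\Omega\times\{t_1\}$.

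On $\Omega$ we have $|\Rm|+|\nabla\phi|^2\le C/\delta$. The tensor $g_\Sigma$ is parallel in the base directions and satisfies $D_tg_\Sigma=0$. In the fiber directions, the derivative of any invariant tensor $w$ is $O(|\nabla\phi||w|)$. It follows that
$$(-\partial_t-\Delta)|\Theta|\le\frac C\delta|\Theta|,\qquad\big|(-\partial_t-\Delta)y\big|\le\frac C\delta|\Theta|.$$
Let $\cH\ge0$ be the bounded solution of $(-\partial_t-\Delta)\cH=0$ on $\Omega\times[t_0,t_1]$ with the same boundary and final values as $y$. Since $t_1/\delta\to0$, the maximum principle gives first $|\Theta|\le C\cH$, and then
$$y\ge\big(1-C(t_1-t)/\delta\big)\cH\ge\cH/2.$$

It remains to bound $\cH$ from below. Let $t_2=\ell^{19/20}<t_1$, and let $d$ be the distance from $\partial\Omega$. Then $\Delta d\le C\delta^{-1/2}$ in the barrier sense, and $|\partial_td|\le Cd/\delta$. As $t_2\ll\delta$, the function $\exp\big(-(d+1)^2/(t_2-t)\big)$ is a subsolution on $\Omega\times[t_0,t_2]$. On $\partial\Omega\times[t_0,t_2]$ we have $\cH\ge e^{\Lambda(t_1-t_2)-C\ell^{-3/5}}$, and $d\le2J$ at $z'$. Therefore, at $(z',t_0)$,
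$$\cH\ge\exp\big(\Lambda t_1-\Lambda t_2-C\ell^{-3/5}-CJ^2/t_2\big).$$
The last three terms in the exponent are $o(\ell^{-11/10})=o(|\log\varepsilon|)$.
\end{proof}

Put $v=v_{\ell',\tau'}-v_{\ell',\varepsilon}$. By \eqref{bump}, applied to the smaller switch,
$$\int v\le-\varepsilon,\qquad\int|z||v|\le C\varepsilon^{1+1/4000}.$$
Near $z'$ the metric $g_A(t_0)$ is negligibly close to the cylinder. So the pairing of $v(z-z')|dz|^2$ with $\Theta(t_0)$ has the form $\int v(z-z')\Gamma(z)\,dz$, where $\Gamma(z')\ge\varepsilon^{-1/10+o(1)}$ by the Claim, and $|\nabla\Gamma|\le\ell^{-C}\varepsilon^{-1/10}$ by \eqref{adj}. Since $\ell^{-C}=\varepsilon^{o(1)}$, we obtain
$$\langle h,\Theta\rangle(t_0)\le-\varepsilon^{9/10+o(1)}.$$
Moreover $\frac d{dt}\langle h,\Theta\rangle=\langle Q,\Theta\rangle$. By \eqref{crude} and \eqref{adj}, the integral of this over $[t_0,t_1]$ is $O(\varepsilon^{3/2})$. Hence $\alpha(t_1)\le-\varepsilon^{0.91}$.

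We now apply Lemma \ref{cone} with $\sigma=0$ and $e\le\varepsilon^{0.98}$. It shows that $\alpha$ remains negative and reaches $-\eta$ at a time
$$\tau\le t_1+2|\log\varepsilon|/\Lambda=O(\ell^{9/10})\le\delta/2.$$
Since $g_A$ is within $\zeta^{1/3}$ of $\bar g$ until then, $g_B$ is tipped at time $\tau$.
\end{proof}

\section{Nonuniqueness}

In this section, we put the switches in a row and pass to the limit. Fix a small $\ell_1$, and define $\ell_k$ recursively by $\delta_{k+1}=\varepsilon_k$. A subscript $k$ refers to the parameters belonging to $\ell_k$. Let $z_k=(10k,0)$.

Given $\sigma_j\in[-\eta_j,\eta_j]$, insert switches of sizes $\ell_1,\dots,\ell_k$ into $\cyl(0)$ at $z_1,\dots,z_k$, and add $\sum_{j\le k}\sigma_j\Psi_j$. Let $g^{(k)}(t)$ be the resulting Ricci flow, and let $g^{(0)}=\cyl$. The flow $g^{(k)}$ has scale $\ell_k$ for $t\le c\ell_k^2$. Since $\ell_{k-1}\ge1/|\log\ell_k|$ and $T_k\ll\ell_{k-1}^2$, the flow $g^{(k-1)}$ is an ambient flow for the $k$-th switch. We denote the corresponding background by $\bar g_k$.

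By Lemma \ref{stab}, the time derivative of $g^{(k)}-\bar g_k$ is bounded in $H^{20}$ on $[0,T_{k+1}]$. As $T_{k+1}\ll\zeta_k$, it follows that
\begin{equation}\label{chain}
\big\|g^{(k)}(T_{k+1})-\bar g_k(T_{k+1})-\sigma_k\Psi_k\big\|_{H^{20}}\le\zeta_k/2.
\end{equation}
So the output \eqref{output} of the $(k+1)$-st switch is an input \eqref{input} for the $k$-th switch, with $t_0=T_{k+1}$.

\begin{lem}\label{finite}
For every $N$ there are two Ricci flows $g_A^N$ and $g_B^N$ on $[0,\frac14]$ with the following properties.
\begin{enumerate}[(1)]
\item Their initial metrics have the form $g^{(N)}(0)$, with the same $\sigma_1,\dots,\sigma_{N-1}$.
\item Both satisfy $|\Rm|\le Ct^{-5/2}$, with $C$ independent of $N$.
\item At time $\frac34\delta_1$, the flow $g_B^N$ has $|\Ric|\ge\frac12$ everywhere, while $g_A^N$ has $|\Ric|\le\frac14$ at some point with $|z-z_1|\le3$.
\end{enumerate}
\end{lem}

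\begin{proof}
Let $Z_{N+1}=\prod_{j\le N}[-\eta_j,\eta_j]$. We define closed sets $Z_N\supset\dots\supset Z_1$ by downward induction. For $\sigma\in Z_{k+1}$ the flow $g^{(N)}$ provides an input for the $k$-th switch. If $k=N$, this is its initial metric. If $k<N$, it is the output of the $(k+1)$-st switch. Let $\cF_k(\sigma)$ be the outcome of this input, and put
$$Z_k=\{\sigma\in Z_{k+1}:\cF_k(\sigma)=-1\}.$$
For $\sigma\in Z_k$ the flow is tipped at time $\delta_k$, by Proposition \ref{hold}. Proposition \ref{release} and \eqref{chain} then provide the next input.

On $Z_{k+1}$ the release times of the smaller switches are fixed. The input is thus produced by finitely many Ricci--DeTurck flows on fixed time intervals, with backgrounds that depend continuously on $\sigma$, and by fixed diffeomorphisms. So $\cF_k$ is continuous on $Z_{k+1}$, and it equals $\pm2$ where $\sigma_k=\pm\eta_k$. By Tietze's theorem, extend $\cF_k$ continuously to the whole cube so that it equals $\pm2$ on these two faces. The Poincar\'e--Miranda theorem gives a point at which all the extensions equal $-1$. By downward induction this point lies in $Z_1$. Let $g_A^N$ be the corresponding flow. In it, every switch is held.

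To define $g_B^N$, keep $\sigma_1,\dots,\sigma_{N-1}$ and take $\sigma_N=-\eta_N$. The $N$-th switch is then tipped at time $0$. Suppose that the $(k+1)$-st switch is tipped at a time $\tau'\le\delta_{k+1}/2$. The ambient flow $g^{(k)}$ is the same for both flows. Hence, by Proposition \ref{release}, their metrics at time $T_{k+1}$ satisfy the hypothesis of Proposition \ref{trigger}, up to isometry. So the $k$-th switch is tipped at a time $\tau\le\delta_k/2$. By induction this holds for all $k$.

At time $T_1$ both flows are within $2\delta_1^{0.99}$ of the cylinder in $H^{20}$, up to isometry. For $\ell_1$ small they therefore continue until time $\frac14$ with uniformly bounded curvature. Together with the estimates of Section 4, this proves (2).

The assertion about $g_B^N$ in (3) is the last statement of Proposition \ref{release}. By Proposition \ref{hold}, at time $\frac34\delta_1$ the metric $g_A^N$ is negligibly close to $\bar g_1$ after a diffeomorphism, and the core of $\bar g_1$ is Ricci-flat. This diffeomorphism is a composition of two kinds of maps. Those of the first kind are supported in the discs $|z-z_k|\le1$, $k\ge2$. The others are DeTurck diffeomorphisms, whose displacements add up to less than $\sum_k\ell_k$. All the backgrounds are close to the cylinder on $1\le|z-z_1|\le3$, so the composition moves no point across this annulus. This proves (3).
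\end{proof}

Now we can prove the main theorems.

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a subsequence of $N\to\infty$ along which each parameter $\sigma_k$ converges. By Lemma \ref{finite}(1), the initial metrics of $g_A^N$ and $g_B^N$ converge smoothly on compact sets to the same metric $g_0$. It is complete, and it equals $\cyl(0)$ outside the discs $|z-z_k|\le C\sqrt{\delta_k}$. The total volume over these discs is $O(\delta_1)$.

On each compact set, Theorem \ref{pseudo} bounds the curvature for a short time, uniformly in $N$. Lemma \ref{finite}(2) bounds it afterwards. By the local derivative estimates, a further subsequence converges smoothly on compact subsets of $M\times[0,\frac14]$. The limits are Ricci flows $g_A$ and $g_B$ with initial metric $g_0$ and with $|\Rm|\le Ct^{-5/2}$.

The annuli $10k+4\le|z|\le10k+6$ stay a definite distance away from all the switches. By Theorem \ref{pseudo} and Lemma \ref{finite}(2), their curvature is bounded on $[0,\frac14]$, uniformly in $k$ and $N$. So at every time each of them has width at least some $c>0$. A divergent path crosses infinitely many of these annuli. Hence both limit flows are complete.

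By Lemma \ref{finite}(3), $g_A$ and $g_B$ are not isometric at time $\frac34\delta_1$. Both have bounded curvature on $[t,\frac14]$ for every $t>0$. If they were isometric at one positive time, then forward and backward uniqueness \cite{CZ,K1} would make them isometric at all positive times. So they are isometric at none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldim}]
Take the products of $g_A$ and $g_B$ with the flat metric on $\R^{n-4}$. At time $\frac34\delta_1$ they are still distinguished by $\inf|\Ric|$.
\end{proof}

\end{document}
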